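# Proof of Site-Dilution-Induced Antiferromagnetic Long-Range Order in a Two-Dimensional Spin-Gapped Heisenberg Antiferromagnet with Large Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random site dilution of the spin-$S$ coupled-dimer Heisenberg antiferromagnet on a square lattice is treated rigorously for interdimer couplings of order $S^{-2}$, a range that includes a spin-gapped phase of the pure system. It is proved that every concentration $x$ between zero and the percolation threshold gives antiferromagnetic long-range order in the ground state once $S$ is large enough. At small $x$ the condition $x\ge C/(\ln S)^2$ suffices. The staggered magnetization is determined asymptotically and is carried by the spins released from the dimers. The cases $S=1/2$ and $S=1$ are not covered.

---

A small amount of nonmagnetic impurity can turn a spin-gapped magnet into an ordered one. This site-dilution-induced antiferromagnetic long-range order (AF-LRO) has been observed in the spin-Peierls compound CuGeO$_3$ and in the Haldane compound PbNi$_2$V$_2$O$_8$ [1]. In the accepted picture, each vacancy releases an effective spin, and these spins order through weak unfrustrated couplings mediated by the singlet background [2].

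Yasuda, Todo, Matsumoto and Takayama supported this picture by quantum Monte Carlo simulations of two-dimensional systems with $S=1/2$ and $1$ [3]. Later studies have been numerical or have used approximate renormalization [4], and we have found no proof in the literature. The standard proofs of AF-LRO need reflection positivity [5], which quenched vacancies destroy. A recent extension reaches nonuniform couplings, but only nearly uniform ones in three or more dimensions [6]. It does not apply to a host that has no order of its own.

In the present work we prove the phenomenon for the Hamiltonian of Ref. [3] at large $S$. The strategy is taken from OpenAI's proof of ferromagnetic order [7]: loops are pinned, the unpinned loops are exposed, zero-free polynomials give concentration, and a bound for sparse sets is proved by downward induction on the pins. We add three ingredients. They are an estimate, uniform in $S$, for the transmission of loops through singlets, the removal of a pin from a whole spin at polynomial cost, and a comparison of two pinned sets that controls the structure factor of the symmetric ground state.

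The system is defined on an $L\times L$ torus with even $L$ by

$$
{\cal H}=\sum_{\langle ij\rangle}J_{ij}\,{\bf S}_i\cdot{\bf S}_j .\tag{1}
$$

Horizontal couplings alternate between $1$ and $\alpha$, the bonds of strength $1$ form columns of dimers, and vertical couplings equal $J'$. Each site is vacant independently with probability $x$, and the sum runs over occupied sites. As in Ref. [3],

$$
M_{\rm s}^2=\lim_{L\to\infty}\lim_{\beta\to\infty}\frac{3}{L^4}\sum_{i,j}(-1)^{|r_i-r_j|}\,\overline{\langle S_i^zS_j^z\rangle},\tag{2}
$$

where the overline is the disorder average. Our lower bounds refer to the lower limit in $L$ and our upper bounds to the upper limit.

An occupied site whose dimer partner is vacant is called a *free spin*. Let $\rho(x)$ be the probability that a given site of the infinite lattice is a free spin in an infinite cluster. It is positive for $0<x<x_{\rm cl}\simeq0.407$, where $x_{\rm cl}$ is the percolation threshold, and $\rho(x)=x+O(x^2)$. Put $g=S^2\max(\alpha,J')$. The phase boundary of a pure dimer system is expected at $g$ of order one [8].

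**Theorem.**

(a) *There is $g_0>0$, independent of $S$, such that for $g\le g_0$ the pure system has a unique ground state, a gap bounded below uniformly in $L$, and $M_{\rm s}=0$.*

(b) *Let $0<x<x_{\rm cl}$ and $0<\lambda,\delta<1$. There is $S_0$ such that*

$$
M_{\rm s}\ge(1-\delta)\rho(x)S\tag{3}
$$

*whenever $S\ge S_0$ and both $\alpha S^2$ and $J'S^2$ lie in $[\lambda,1/\lambda]$. For $x\le x_0(\delta)$ one may take $S_0=\exp[C(\lambda,\delta)/\sqrt x\,]$.*

(c) *For all $S$ and $x$, $M_{\rm s}\le[\rho(x)+Cg^{1/4}]\sqrt{S(S+1)}$.*

Thus, for $\alpha=J'=g/S^2$ with $0<g\le g_0$ and large $S$, the pure system is gapped and the diluted one is ordered. Moreover, $M_{\rm s}/S\to\rho(x)$ when $S\to\infty$ and then $g\to0$. Constants $C$ are absolute unless a dependence is shown.

First we dispose of the pure system. By Theorem 1 of Ref. [9], a translation-invariant sum of on-site terms with a nondegenerate ground state and gap $1$ keeps a unique, uniformly gapped ground state under finite-range perturbations of small norm. The permitted norm depends only on the lattice dimension and the range. We take two vertically adjacent dimers as one site. A dimer has gap $1$ for every $S$, and each interdimer bond has norm at most $3g$, so the theorem applies. For the staggered magnetization operator $\cal M$, a gap $\Delta$ gives $\langle{\cal M}^2\rangle\le\langle[{\cal M},[{\cal H},{\cal M}]]\rangle/2\Delta=O(L^2)$. This proves (a).

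Now we turn to (b), using the loop representation [10]. Put $d=2S$ and regard each spin as the symmetric part of $d$ spins $1/2$, drawn as lines in imaginary time. After a rotation by $\pi$ about the $y$ axis on one sublattice, two lines on neighboring sites interact through ${\bf s}\cdot{\bf s}'=\frac14-\frac12e$, where $e=|{\uparrow\uparrow}+{\downarrow\downarrow}\rangle\langle{\uparrow\uparrow}+{\downarrow\downarrow}|$. Hence $e^{-\beta\cal H}$ is proportional to the mean of a time-ordered product of operators $e$, called *bars*. They occur at Poisson rate $J_{ij}/2$ on each of the $d^2$ pairs of lines of a bond. A bar joins the two lower ends to each other, and likewise the two upper ends.

The projector on the symmetric part is the mean of a uniformly random permutation of the $d$ lines. It commutes with $\cal H$ and may be inserted repeatedly. On each site of an intact dimer we put independent permutations at the beginning and at the end of every unit time interval. On each free spin we put one at every multiple of an integer time $\tau$, chosen below, and call it a *node*. We let $\beta\to\infty$ through multiples of $\tau$. The lines close into loops, which we orient upward on one sublattice and downward on the other.

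Given a set $U$ of nodes, the *pins*, a loop that avoids $U$ is called a *hole*. The law $\mathbb P_U$ weights a configuration by $2^{\#\rm holes}$, colors each hole up or down by a fair coin, and colors all other loops up. Its normalization $Z_U$ decreases as $U$ grows. The law $\mathbb P_\emptyset$ describes the Gibbs state: the staggered $z$ component of a spin is $S(1-2p)$, where $p$ is the fraction of its lines that are down. In particular, every term in Eq. (2) is nonnegative. Cutting the loops at a set of nodes produces oriented *strands*, with $d$ leaving and $d$ entering each of these nodes.

**Lemma 1.** *Let $X$ be a set of nodes disjoint from $U$. Prescribe the down fraction $p_v$ at each $v\in X$, and put $p_v=0$ on $U$. The $\mathbb P_U$-probability of these values is at most*

$$
(d+1)^{|X|}\;\mathbb E_{U\cup X}\exp\Big[-\tfrac12\sum_{u\to v}(p_u-p_v)^2\Big],\tag{4}
$$

*where the sum is over the strands obtained by cutting at $U\cup X$.*

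*Proof.* Color the strands so that $p_vd$ incoming and $p_vd$ outgoing ones are down at each $v$. The permutation at $v\in X$ respects the colors with probability

$$
\binom{d}{p_vd}^{-1}\le(d+1)\,p_v^{\,p_vd}(1-p_v)^{(1-p_v)d}.
$$

Distribute the last two factors over the strand ends, as $\sqrt{p_v}$ for a down end and $\sqrt{1-p_v}$ for an up end. Then sum over all colorings. Writing $p=\sin^2\vartheta$, a strand contributes $\cos(\vartheta_u-\vartheta_v)\le e^{-(p_u-p_v)^2/2}$. The uncut loops supply the weight of $\mathbb P_{U\cup X}$, and $Z_{U\cup X}\le Z_U$. ∎

In the next two lemmas $U$ is the disjoint union of $X_1$ and $X_2$. After cutting at $U$, let $k$ be the number of strands from $X_1$ to $X_2$. It equals the number from $X_2$ to $X_1$.

**Lemma 2.** *If $N=\min(|X_1|,|X_2|)$ and $0\le s\le1$, then*

$$
\mathbb E_U(1-s)^k\le\exp(-s\,\mathbb E_Uk+s^2dN/2).\tag{5}
$$

*Proof.* Associate with a tensor the polynomial in which each down index contributes its own variable. Up to renaming, both $1+te$ and $1+t\times({\rm transposition})$, with $t\ge0$, give

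$$
(1+u_1v_1)(1+u_2v_2)+t(1+u_1v_2)(1+u_2v_1).
$$

This has no zero in the open unit polydisk. Indeed, $u\mapsto(1+uv_1)/(1+uv_2)$ maps the disk to a convex set not containing $0$, so a quotient of two of its values is never negative.

For polynomials with positive constant term, absence of zeros in the polydisk is preserved by tensor products and by contraction of two indices (Asano's lemma [11]). It is also preserved by limits, by Hurwitz's theorem. Time evolutions and symmetrizers are limits of products of the above factors. Leaving the indices at $U$ open, we conclude that $\mathbb E_U\prod_{\rm strands}(1+u_{\rm start}v_{\rm end})$ has no zero in the polydisk.

Set the start variables on $X_1$ equal to $u$, the end variables on $X_2$ equal to $v$, and all others to zero. With $w=uv$ this gives $\mathbb E_U(1+w)^k=\prod_j(1+z_jw)$. There are at most $dN$ factors, $|z_j|\le1$, and $\sum_jz_j=\mathbb E_Uk$. Equation (5) follows from $|1-sz|\le\exp(-s\,{\rm Re}\,z+s^2/2)$ for $|z|\le1$. ∎

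Cut the loops at all nodes and discard the strands that belong to holes. The rest form a directed multigraph, the *network*, with equal in- and out-degrees. For a function $f$ on the nodes, let ${\cal E}(f)$ be the sum of $[f(u)-f(v)]^2$ over the edges $u\to v$ of the network.

**Lemma 3.** *$\mathbb E_Uk\ge\frac12\mathbb E_U\min_f{\cal E}(f)$, where $f=0$ on $X_1$ and $f=1$ on $X_2$.*

*Proof.* Condition on everything except the permutations at the nodes. Condition also on which strands form holes and on how these are joined. The joining of the network edges is then uniform among those for which every resulting loop meets $U$. For an edge $e$, let $\psi(e)$ be the conditional probability that the first pin reached from $e$ lies in $X_2$.

Fix $v\notin U$ and the joining at all other nodes. Call an edge leaving $v$ an exit if the path from it reaches $U$ before returning to $v$. Permuting the exits preserves the constraint, so a loop entering $v$ by any given edge proceeds to $U$ through a uniformly distributed exit. Hence $\psi(e)=f({\rm head\ of\ }e)$ for a function $f$ with the stated boundary values.

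Since the joining at $v$ is a bijection, the sums of $\psi$ over incoming and over outgoing edges agree. Thus $\sum_{v\to u}[f(v)-f(u)]=0$ for $v\notin U$. Equality of the degrees now gives

$$
{\cal E}(f)=2\sum_vf(v)\sum_{v\to u}[f(v)-f(u)]=2\sum_{e\ {\rm leaving}\ X_2}[1-\psi(e)],
$$

which is twice the conditional mean of $k$. ∎

To use Lemma 3 we must show that the network conducts. Consider $R\times R$ blocks $b$ made of whole dimers, and let $b^*$ and $b^{**}$ be the concentric squares of sides $3R$ and $5R$. A free spin is *deep* if occupied sites connect it to distance $R$ in the maximum norm. A *link* is an occupied path between two free spins whose interior lies in intact dimers, each visited in one stretch. A block is *regular* if it contains a deep free spin and any two deep free spins of $b^*$ are joined by a chain of links in $b^{**}$, each with at most $n$ dimers. Regularity depends only on $b^{**}$.

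For any $q>0$ we can choose $R$ and $n\ge R$, with $xR^2\ge1$, so that a block is irregular with probability at most $q$. For general $x<x_{\rm cl}$, take $n=13R^2$ and $R$ large. By ergodicity, $b$ contains a free spin of the infinite cluster with probability tending to one. The probability that $b^{**}$ contains two distinct clusters of diameter at least $R$ tends to zero [12]. Finally, an occupied path between free spins can be shortened to a chain of links.

For small $x$ a better choice is $R\simeq h/\sqrt x$ and $n=6R$. The block has no vacancy with probability at most $e^{-h^2}$. Except with probability $O(h^4/R)$, any two vacancies of $b^{**}$ differ by at least $3$ in both coordinates. Then every vacancy releases a spin, and those in $b^*$ are deep. Any two of them, $y$ and $y'$, are linked by following the column of $y$, then a row adjacent to $y'$, and then one vertical bond. So $n\le C(q)/\sqrt x$ is possible for $x\le x_0(q)$.

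In a regular block, fix one such link for each pair of free spins of $b^{**}$ that admits one. Let $F(b)$ be the set of free spins chained to the deep ones of $b$. A *cell* is a regular block together with a time slab $[j\tau,(j+1)\tau]$. Its nodes are those of $F(b)$ at the two ends of the slab. A cell has at most $25R^2$ nodes, a node belongs to at most $50$ cells, and face-adjacent cells share a node.

The *region* of a cell consists of the bars on bonds touching $b^{**}$ and the permutations of dimers in $b^{**}$, during the slab. Call two nodes of the cell tied if at least $2\eta d$ strands run from one to the other inside $b^{**}$ and the slab. The cell is *wired* if ties connect all its nodes. This event depends only on the region.

**Lemma 4.** *One can choose $\tau$, $\eta$ and $A$, with $1/\eta$ and $A$ independent of $d$ and at most $e^{C(\lambda)n}$, so that for every $U$ a cell is wired with probability at least $1-A/d$, conditionally on the configuration outside its region.*

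*Proof.* Adding a bar merges two loops or splits one, so it changes the weight by a factor between $1/2$ and $2$. The interdimer bars are therefore conditionally dominated by a Poisson process of twice the rate [13]. This doubled rate is at most $4/\lambda$ per bond.

Fix a link from $y$ to $y'$ and a window of three unit time intervals. Call the window a success if a piece of loop inside it leaves $y$ by a bar, passes through the dimers of the link, and reaches $y'$ by a bar. We bound the probability of success in three steps, conditionally on everything except the bars and permutations of the link and of bonds touching its dimers in this window.

(i) With probability at least $e^{-12(6n+1)/\lambda}$, the window has no interdimer bar on the link or touching its dimers. We condition on this.

(ii) Consider one of the dimers during one unit interval. Let $w_\nu(t)$ be the total weight, including a factor $2$ per internally closed loop, of the configurations in which $\nu$ lines of each site pass through from time $0$ to time $t$. Of the $d^2$ possible new bars, $\nu^2$ lower $\nu$ by one, $d-\nu$ close a loop, and the others do neither. Therefore

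$$
2\dot w_\nu=(\nu+1)^2w_{\nu+1}+(d-\nu-\nu^2)w_\nu .
$$

The solution is $w_\nu=e^{td/2}(\nu+1)c_\nu(t)/(d+1)$, where $c_\nu(t)$ is the law of a pure death process started at $d$ with rates $\omega_\nu=\nu(\nu+1)/2$.

Since $\sum_{\nu\ge1}1/\omega_\nu<\infty$, the probability $c_0(1)$ is bounded below uniformly in $d$. For $\nu\ge1$, the exponential Markov inequality for the sum of the holding times gives

$$
\sum_{j\ge\nu}c_j(1)\le e^{-\omega_\nu/2}\prod_{j\ge\nu}\Big(1-\frac{\omega_\nu}{2\omega_j}\Big)^{-1}\le e^{-\nu(\nu+1)/4+\nu+1}.
$$

Given $\nu$, the permutations at the two ends make the pattern of connections uniform. Pairing the through lines at random by $\nu$ extra bars gives a uniform pattern with $\nu=0$, and lowers the weight of the external loops by at most $2^\nu$. Hence, whatever the external configuration, $\nu=0$ has probability at least

$$
c_0(1)\Big/\sum_\nu(\nu+1)2^\nu c_\nu(1)\ \ge\ c_*>0,\tag{6}
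$$

with an absolute constant $c_*$. So with probability at least $c_*^{2n}$, every dimer of the link has $\nu=0$ in both the first and the third interval.

(iii) On this event the loops meeting the middle interval stay inside their dimers. Their boundary pairings are uniform, so they are distributed as in independent isolated singlets. Acting on a singlet, $S^z$ of either site creates a triplet of energy $1$. Two uniformly chosen lines on prescribed sites of a dimer, at times $t$ and $t'$ in the middle interval, thus lie on one loop with probability

$$
\frac4{d^2}\,\frac{S(S+1)}3\,e^{-|t-t'|}\ge\frac19 .
$$

Now insert one bar in the middle interval on each interdimer bond of the link. Each insertion has total rate at least $2\lambda$ and costs at most a factor $2$. If in every dimer the two insertion points lay on one loop, the bars chain these loops together and the window is a success. Altogether, success has conditional probability at least

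$$
p_*=e^{-12(6n+1)/\lambda}\,c_*^{2n}\,\lambda^{n+1}\,9^{-n}.\tag{7}
$$

Put $\kappa=10^{-5}p_*\lambda^2$ and $\tau=3\lfloor\kappa d\rfloor$. The number of successes of a link in the slab dominates a binomial variable with $\lfloor\kappa d\rfloor$ trials and parameter $p_*$. The numbers of bars on the $d$ lines of a free spin are dominated by independent Poisson variables of mean $\mu=36\kappa/\lambda<1/2$. By Chebyshev's inequality, the following hold with probability at least $1-A/d$, where $A$ is polynomial in $R$ and $1/\kappa$:

- every chosen link has at least $p_*\kappa d/2$ successes;
- every spin of $F(b)$ has at most $2\mu^2d$ bars on lines that carry more than one bar;
- every spin of $F(b)$ has at least $d/2$ lines without a bar.

A success whose two end bars are alone on their lines extends to a strand from a node of $y$ to a node of $y'$. The orientation fixes which nodes these are. There are at least $p_*\kappa d/2-4\mu^2d\ge p_*\kappa d/4$ such strands. The lines without bars tie the two nodes of each spin. The lemma follows with $\eta=p_*\kappa/8$. ∎

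Call a node *hollow* if at least $\eta d$ of its lines belong to holes. Call a cell *good* if it is wired and has no hollow node, and *bad* otherwise. In a good cell $c$, each tie contains at least $\eta d$ network edges. Hence, for any two of its nodes,

$$
[f(u)-f(v)]^2\le r\,{\cal E}_c,\qquad r=\frac{25R^2}{\eta d},\tag{8}
$$

where ${\cal E}_c$ is the part of ${\cal E}(f)$ due to edges between nodes of $c$. Note that $\sum_c{\cal E}_c\le50\,{\cal E}(f)$.

Next we pass to large scales. Let $\ell$ be an absolute integer, fixed in Lemma 5. Let $K$ be maximal with $(2\ell)^KR\le L-6R$, and put $m=\lfloor(L-6R)/\ell^KR\rfloor$, so that $2^K\le m<2\ell\,2^K$. We use an $m\times m$ array of *top squares* of side $\ell^KR$, which covers a fraction $1-o(1)$ of the torus. Each is subdivided into squares of levels $j\le K$, with side $\ell^jR$.

A square of positive level is regular if at most one of its $\ell^2$ subsquares is irregular. A square is *retained* if it and all the squares containing it are regular. We count defects by binary trees, as in Ref. [14]. An irregular square of level $j$ contains $2^j$ irregular blocks forming the leaves of a binary tree, which can be chosen in at most $\ell^{4\cdot2^j}$ ways. At least $1/25$ of the leaves have disjoint $b^{**}$. So the square is irregular with probability at most $(\ell^4q^{1/25})^{2^j}$.

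Let $q'$ be the sum of these bounds over all $j\ge0$. We fix $q$ so small that $q'<1$ and

$$
x\sqrt{2q'}\le\delta\rho(x)/4 .\tag{9}
$$

For small $x$ this choice depends only on $\delta$. All top squares are regular with probability $1-o(1)$, and we now fix such a sample.

A *box* of level $j$ is a retained square of level $j$ times one of the consecutive intervals of length $\ell^j\tau$ in $[0,\ell^K\tau]$, where $\beta>\ell^K\tau$. Boxes of level $0$ are cells, and from now on we use only these cells. A box of positive level lacks at most one column of subboxes. It is good if at most one of its subboxes is bad.

A set of at most $2^K$ nodes is *sparse* if each node can be assigned to one of its cells so that every box of level $j$ receives at most $2^j$ nodes. We fix such an assignment, and call a node *safe* if its assigned cell and all boxes containing that cell are good.

**Lemma 5.** *Suppose that all top boxes are good. For every $f$ there is a number $\bar f$ such that, for every sparse $X$,*

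$$
\sum_{v\in X\ {\rm safe}}[f(v)-\bar f\,]^2\le C_1r\,{\cal E}(f),\tag{10}
$$

*with an absolute constant $C_1\ge1$.*

*Proof.* We attach a number $\phi(B)$ to each good box. For a cell it is the value of $f$ at one of its nodes. In a higher box, delete from the three coordinate ranges the coordinates of the missing column and of the bad subbox, if any. This leaves a product set with at least $\ell-2$ values in each direction. Every axis-parallel row through it consists of good subboxes. Let $\phi(B)$ be the mean of $\phi$ over the product set, and put ${\cal E}_B=\sum_{c\subset B}{\cal E}_c$. We claim that face-adjacent good boxes of level $j$ satisfy

$$
[\phi(B)-\phi(B')]^2\le2r\,8^{-j}({\cal E}_B+{\cal E}_{B'}).\tag{11}
$$

For $j=0$ this follows from Eq. (8). For boxes of level $j+1$, let $\cal D$ be the sum of squared differences of $\phi$ over adjacent good subboxes of $B\cup B'$. By induction, ${\cal D}\le12r\,8^{-j}({\cal E}_B+{\cal E}_{B'})$.

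The variance of $\phi$ along a row of one box is at most $\ell$ times the contribution of that row to $\cal D$. A variance under a product measure is at most the sum of the mean variances in the coordinate directions. So the variance over either product set is at most $\ell{\cal D}/(\ell-2)^2$.

At least $(\ell-4)^2$ rows of length $2\ell$ pass through both product sets, and they cover at least half of each. The means over the two covered parts differ in square by at most $2\ell{\cal D}/(\ell-4)^2$. Each differs in square from the corresponding full mean by at most twice the variance. Thus $[\phi(B)-\phi(B')]^2\le C{\cal D}/\ell$, and Eq. (11) follows once $\ell$ is fixed large enough.

The good subboxes of a good box are connected, because the product of a connected graph and a path stays connected when one vertex is removed. For the boxes $B_0\subset\dots\subset B_K$ of a safe node we therefore have

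$$
[\phi(B_j)-\phi(B_{j+1})]^2\le12\ell^3r\,8^{-j}{\cal E}_{B_{j+1}} .
$$

Let $\bar f=\phi(B)$ for one fixed top box $B$. A path of at most $2m$ top boxes gives $[\phi(B_K)-\bar f\,]^2\le Cmr\,8^{-K}{\cal E}(f)$.

Combine these bounds and Eq. (8) by the Schwarz inequality with weights $2^j$, and sum over $v$. Each $B_{j+1}$ occurs at most $2^{j+1}$ times, and $\sum_j2^j2^{j+1}8^{-j}$ converges. The last term is controlled by $|X|m8^{-K}\le2\ell$. ∎

We can now close the induction. Call $U$ *large* if it contains a sparse set of $2^K$ nodes. Put $\varepsilon=(600\ell^6R^2)^{-100}$ and $\gamma=\eta/(800C_1R^2)$, and assume

$$
A/d\le\varepsilon,\qquad2(d+1)^2e^{-\gamma^2\eta^2d/32}\le\varepsilon .\tag{12}
$$

We show that, when $L$ is large, every large $U$ satisfies

$$
\mathbb P_U(\text{all nodes of }X\text{ are hollow})\le\varepsilon^{|X|}\quad\text{for all sparse }X.\tag{13}
$$

Suppose first that Eq. (13) holds for a given $U$. A bad box of level $j$ contains a binary tree of $2^j$ bad cells, chosen in at most $\ell^{6\cdot2^j}$ ways. There are two cases. If at least half of these cells are unwired, at least $2^j/72$ unwired ones have disjoint regions, and Lemma 4 applies to them. Otherwise at least half contain a hollow node. Choosing one in each gives at least $2^j/100$ distinct nodes, which form a sparse set, and Eq. (13) applies. Counting the choices, we obtain

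$$
\mathbb P_U(\text{a given box of level }j\text{ is bad})\le(30\ell^6R^2\varepsilon^{1/100})^{2^j}=20^{-2^j}.
$$

In particular, a node of a sparse set is unsafe with probability less than $1/16$.

Split $U$ into $X_1$ and $X_2$, where $N=\min(|X_1|,|X_2|)$ and each part contains a sparse set of $N$ nodes. By Markov's inequality, with probability at least $1-\frac18-\frac18-m^220^{-2^K}\ge\frac12$, all top boxes are good and at least half of each sparse set is safe. For $f=0$ on $X_1$ and $f=1$ on $X_2$, Lemma 5 then gives ${\cal E}(f)\ge N/(8C_1r)$. By Lemma 3, $\mathbb E_Uk\ge\gamma dN$. For $0<a\le1$, Lemma 2 with $s=\gamma a^2/4$ yields

$$
\mathbb E_U\,e^{-a^2k/2}\le e^{-\gamma^2a^2dN/8}.\tag{14}
$$

Now let $U$ be large, and assume Eq. (13) for all its strict supersets. Pins are never hollow, so we may take $X$ nonempty and disjoint from $U$. This also settles the initial case, in which all nodes are pinned.

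Given the loops, at least half of the hole lines at a node are down with probability at least $1/2$. These events are increasing in the independent colors, so they are positively correlated by the Harris inequality. The left side of Eq. (13) is therefore at most $2^{|X|}\,\mathbb P_U(p_v\ge\eta/2\text{ on }X)$. Sum Lemma 1 over the values $p_v$, and apply Eq. (14) to the pin set $U\cup X$ with parts $U$ and $X$ and $a=\eta/2$. The result is at most

$$
\big[2(d+1)^2e^{-\gamma^2\eta^2d/32}\big]^{|X|}\le\varepsilon^{|X|}.
$$

This proves Eq. (13), and with it Eq. (14), for every large $U$.

It remains to remove the pins. Let $Y$ be the set of deep free spins in retained blocks, identified with their nodes at time $0$. Suppose that $|Y|\ge\zeta L^2$, where $\zeta=\delta\rho/4$. Put $a=1/\lceil72/\delta\rceil$ and $N=2^K$, and assume in addition that

$$
8a^{-2}(d+1)^4e^{-\gamma^2a^2d/8}\le1 .\tag{15}
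$$

Any $N$ spins of $Y$ in distinct top squares form a sparse set. For two disjoint sets $X_1,X_2$ of this kind and any $z$, Lemma 1 with $U=\emptyset$ and Eq. (14) give

$$
\mathbb P_\emptyset(p\le z\text{ on }X_1,\ p\ge z+a\text{ on }X_2)\le\big[(d+1)^4e^{-\gamma^2a^2d/8}\big]^N.\tag{16}
$$

Let $G_z$ be the event that at least a fraction $a$ of $Y$ has $p\le z$ and at least a fraction $a$ has $p\ge z+a$. Draw $2N$ spins independently and uniformly from $Y$. A top square holds at most a fraction $1/(\zeta m^2)$ of $Y$, and $N/m^2\to0$. On $G_z$, with probability at least $(a/2)^{2N}$, the drawn spins therefore lie in distinct top squares and realize the event in Eq. (16). By Eq. (15), $\mathbb P_\emptyset(G_z)\le2^{-N}$.

Suppose that $G_z$ fails for every multiple $z$ of $a$ in $[0,1]$. Take the least such $z$ for which a fraction $a$ of $Y$ has $p\le z$. All but a fraction $2a$ of the values $p_y$ then lie within $a$ of $z$, so their empirical variance is at most $3a$. The staggered components $\sigma_y=S(1-2p_y)$ satisfy $\langle\sigma_y^2\rangle=S(S+1)/3$ by isotropy. Hence, for large $L$ and uniformly in $\beta>\ell^K\tau$,

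$$
3\Big\langle\Big(\sum_{y\in Y}\sigma_y\Big)^2\Big\rangle\ge(1-36a)S^2|Y|^2 .\tag{17}
$$

The mean number of deep free spins in the top squares is at least $[\rho-o(1)]L^2$. The number of free spins in one block has second moment at most $2(xR^2)^2$, and a block fails to be retained with probability at most $q'$. By the Schwarz inequality and Eq. (9), discarding such blocks loses at most $\delta\rho L^2/4$ on average. Samples with $|Y|<\zeta L^2$ lose at most the same amount, and samples with an irregular top square lose $o(L^2)$.

The terms of Eq. (2) omitted in Eq. (17) are nonnegative. Jensen's inequality now gives $M_{\rm s}\ge(1-\delta/2)(1-36a)^{1/2}\rho S$, which implies Eq. (3).

The only conditions on $S$ are Eqs. (12) and (15). Since $R$, $A$ and $1/\eta$ are at most $e^{C(\lambda)n}$, they hold for $d\ge e^{C(\lambda,\delta)n}$. For small $x$ we have $n\le C(\delta)/\sqrt x$. This completes the proof of (b).

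Part (c) shows where the ordered moment resides. Let $Q_D$ project on the nonsinglet states of an intact dimer $D$. Compare the ground state with a product of singlets and unpolarized free spins, in which the interdimer energy vanishes. This gives $\sum_D\langle Q_D\rangle\le CgL^2$.

The staggered moment $O_D$ of a dimer has norm $2S$ and zero expectation in the singlet, so $O_D=Q_DO_D+(1-Q_D)O_DQ_D$. Hence $|\langle O_DO_{D'}\rangle|\le8S^2\langle Q_D\rangle^{1/2}$ for $D\ne D'$, and

$$
\Big\langle\Big(\sum_DO_D\Big)^2\Big\rangle\le CS^2g^{1/2}L^4+O(L^2).
$$

For free spins, $3|\langle S_y^zS_{y'}^z\rangle|\le S(S+1)$, and different clusters are uncorrelated. Pairs that include a spin which is not deep thus contribute $O(R^2L^2)$. The density of deep free spins obeys the law of large numbers, and its limit tends to $\rho(x)$ as $R\to\infty$. The triangle inequality for the free-spin and dimer parts of $\cal M$ proves (c).

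The threshold $S_0=e^{C/\sqrt x}$ has the same dependence on $x$ as the inverse of the typical effective coupling estimated in Ref. [3]. In effect, the proof requires the spin to exceed a power of the ratio between the strongest and the typical couplings of the free spins. When $x\to0$ at fixed $S$, this ratio diverges, and nearby free spins can lock into singlets before they order. Our argument does not treat that regime. The absence of a critical concentration at fixed $S$, and the values $S=1/2$ and $1$ simulated in Ref. [3], are therefore not settled here.

In summary, independent random vacancies produce AF-LRO in an isotropic two-dimensional antiferromagnet whose pure ground state is a gapped singlet. This holds at every concentration between zero and the percolation threshold for sufficiently large spin, and at small concentration as soon as $x\ge C/(\ln S)^2$. In the limit of large spin and weak interdimer coupling, the staggered magnetization is $S$ times the density of free spins in the infinite cluster.

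---

[1] M. C. Martin *et al.*, Phys. Rev. B **56**, 3173 (1997); Y. Uchiyama *et al.*, Phys. Rev. Lett. **83**, 632 (1999).

[2] E. F. Shender and S. A. Kivelson, Phys. Rev. Lett. **66**, 2384 (1991); N. Nagaosa *et al.*, J. Phys. Soc. Jpn. **65**, 3724 (1996); S. Wessel *et al.*, Phys. Rev. Lett. **86**, 1086 (2001).

[3] C. Yasuda, S. Todo, M. Matsumoto and H. Takayama, arXiv:cond-mat/0101337.

[4] C. Yasuda *et al.*, arXiv:cond-mat/0204397; T. Roscilde, arXiv:cond-mat/0602524; Y.-C. Lin *et al.*, arXiv:cond-mat/0604126; L. Liu *et al.*, arXiv:1804.06108.

[5] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988). For the uniform square lattice with $S=1/2$, see N. Chadha *et al.*, arXiv:2611.03241.

[6] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[7] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (24 September 2026), github.com/openai/math. Lemmas 2 and 3 are counterparts of its pin test and next-pin formula.

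[8] M. P. Gelfand *et al.*, arXiv:cond-mat/9705201.

[9] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006), arXiv:math-ph/0412040.

[10] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[11] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971). For the tensor formulation, see B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605.

[12] M. D. Penrose and A. Pisztora, Adv. Appl. Probab. **28**, 29 (1996).

[13] H.-O. Georgii and T. Küneth, J. Appl. Probab. **34**, 868 (1997).

[14] V. Sidoravicius and A.-S. Sznitman, arXiv:0908.2206; B. Ráth, arXiv:1407.8460.
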